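\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lm}{Lemma}[section]
\newtheorem{theor}{Theorem}[section]
\newtheorem{co}{Corollary}[section]
\def\Proof{\noindent{\sl Proof.}\ }
\def\Aut{\mathop{\rm Aut}\nolimits}

\title{Wild automorphisms of free associative algebras\\ of every rank greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 3$ and every field $F$, we construct wild automorphisms and wild coordinates of the free associative algebra of rank $n$ over $F$. This completes the solution of Cohn's problem. Moreover, the automorphism group is not generated by the tame automorphisms, the automorphisms coming from rank $n-1$, and any set of automorphisms of bounded degree.
\end{abstract}

\section{Introduction}

Let $F$ be a field and let $B_n$ be the free associative $F$-algebra with unit of rank $n$. A {\em basis} of $B_n$ is an ordered system $X=(X_1,\ldots,X_n)$ of free generators. We fix one basis and identify each automorphism with the image of this basis. An automorphism is {\em elementary} if it replaces one generator $X_i$ by $\alpha X_i+f$, where $\alpha\in F^*$ and $f$ does not involve $X_i$, and fixes the others. Products of elementary automorphisms are {\em tame} and form a group $TA(B_n)$. All other automorphisms are {\em wild}. A {\em wild coordinate} is a component of an automorphism which is not a component of any tame one.

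P.\,Cohn asked whether all automorphisms of $B_n$ are tame \cite[Problem 1.74]{Dnestr}. The answer is positive for $n=2$ \cite{Czer,Makar}, and for free Lie algebras it is positive in every finite rank \cite{Cohn64}. Umirbaev \cite{U07} gave a negative answer for $n=3$ in characteristic $0$, by showing that the Anick automorphism
\[
(x+z(xz-zy),\ y+(xz-zy)z,\ z)
\]
is wild. Drensky and Yu \cite{DY} then found wild coordinates in the same algebra. Both proofs depend on the Shestakov--Umirbaev theory \cite{SU} of polynomial automorphisms in three variables. Kuroda \cite{Kuroda} has recently extended the wildness of the Nagata automorphism, proved in \cite{SU}, to characteristic at least $7$.

For $n\geq 4$ Cohn's problem has remained open (see \cite{U24}). The Anick automorphism becomes tame when a fourth variable is added \cite{Smith}. Wild automorphisms of free metabelian associative algebras of all ranks $n\geq3$ were found in \cite{U26}, but it is shown there that they do not lift to $B_n$. We settle all remaining cases of the problem.

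\begin{theor}\label{tA}
Let $F$ be any field and let $n=k+2\geq 3$. In the algebra $B_n=F\langle x,y,z_1,\ldots,z_k\rangle$ put
\[
a=z_1^2z_2^2\cdots z_k^2,\qquad w=xz_1-ay .
\]
Then the automorphism
\[
(x+aw,\ y+wz_1,\ z_1,\ldots,z_k)
\]
is wild, and $x+aw$ is a wild coordinate.
\end{theor}

In fact much larger subgroups than $TA(B_n)$ are proper. By the {\em degree} of an automorphism we mean the largest degree of a component of it or of its inverse. We embed $\Aut B_{n-1}$ in $\Aut B_n$ by fixing the last generator. For an integer $L\geq 1$ let $G_L$ be the group generated by $TA(B_n)$, by $\Aut B_{n-1}$, and by all automorphisms of degree at most $L$. Put $G_0=TA(B_n)$.

\begin{theor}\label{tB}
For every field $F$, every $n\geq 3$ and every $L$, the subgroup $G_L$ has infinite index in $\Aut B_n$.
\end{theor}

Thus new wild automorphisms appear in each rank, and no finite list of additional generators suffices. We also obtain an analogue in all ranks of the matrix criterion of \cite{U07}, wild automorphisms that are trivial modulo any given nonzero T-ideal, and wild automorphisms of free alternative and free Jordan algebras.

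The proof makes no use of polynomial automorphisms. The derivations of $B_n$ into a suitable bimodule that vanish on $z_1,\ldots,z_k$ form a free module of rank two. Those that also vanish on $w$ are the multiples of one derivation $\Theta$. Each basis of $B_n$ with positive weights defines a norm on this module. We show that exactly one derivation $D$ with $D(w)=1$ has smaller norm than $\Theta$. It cannot change when the weights vary, and it follows that it is an invariant of bases up to tame automorphisms.

Several ingredients come from earlier work. The derivatives are those of Dicks and Lewin \cite{DL}, and the main tool is Cohn's weak algorithm \cite{Cohn}. The automorphisms are modelled on Anick's example and its generalizations in \cite{DY}. Joining tame bases by paths of weighted degree functions is an idea used for polynomial rings by Lamy and Przytycki \cite{LP}. Our use of Euclidean division after extension of coefficients was suggested by the study of $GL_2$ in \cite{Nagao,Cohn66,KM}.

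Section 2 states the theorem on the invariant (Theorem \ref{t1}) and derives all the results above from it. Section 3 contains the degree estimates. Theorem \ref{t1} is proved in Section 4.

\section{Main results}

From now on $n=k+2\geq 3$, $Z=(z_1,\ldots,z_k)$, $B=F\langle x,y,Z\rangle$ and $C=F\langle Z\rangle$.

The algebra $B$ embeds in a division $F$-algebra $K$, for instance in the ring of Malcev--Neumann series on a free group \cite{Neumann}. Composing with the reversal of words, we get an injective $F$-linear anti-homomorphism $\gamma:B\to K$. Put
\[
\Lambda=K\otimes_F B .
\]
We regard $K$ and $B$ as subrings of $\Lambda$ which commute with each other. For any basis $X$ of $B$, the words in $X$ form a $K$-basis of $\Lambda$. In particular, $\Lambda$ is a domain.

By a {\em derivation} we mean an $F$-linear map $D:B\to\Lambda$ such that
\[
D(fg)=fD(g)+\gamma(g)D(f),\qquad f,g\in B.
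\]
Derivations form a right $\Lambda$-module ${\cal D}$, where $(D\lambda)(f)=D(f)\lambda$. The values of a derivation on a basis $X$ can be prescribed arbitrarily. Hence ${\cal D}$ is free on the Fox derivatives $\partial_1,\ldots,\partial_n$, defined by $\partial_j(X_i)=\delta_{ij}$. For a word $u$ in $X$ and for $h\in B$ we have
\begin{equation}\label{fox}
\partial_j(u)=\sum_{u=u'X_ju''}\gamma(u'')u',\qquad D(h)=\sum_{j}\partial_j(h)D(X_j).
\end{equation}
The elements $\gamma(u'')u'$ are linearly independent over $F$ for distinct pairs of words $(u',u'')$. So, in any characteristic, $\partial_j(h)=0$ if and only if $h$ does not involve $X_j$.

Give the elements of $X$ real weights $\omega=(\omega_1,\ldots,\omega_n)$, $\omega_j\geq 0$. We call $\omega$ {\em positive} if all $\omega_j>0$, and speak of {\em unit weights} if all $\omega_j=1$. Let $|\lambda|=|\lambda|_{X,\omega}$ be the largest weight of a word occurring in $\lambda\in\Lambda$, with $|0|=-\infty$. Then $|\lambda\mu|=|\lambda|+|\mu|$. For positive $\omega$ we have $|\lambda|>0$ exactly when $\lambda\notin K$. The {\em norm} of a derivation is
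\[
\|D\|=\|D\|_{X,\omega}=\max_j\,(|D(X_j)|-\omega_j).
\]
It satisfies $\|D\lambda\|=\|D\|+|\lambda|$ and $\|D+D'\|\leq\max(\|D\|,\|D'\|)$. For fixed $D\neq0$ it is continuous in $\omega$. By (\ref{fox}),
\begin{equation}\label{norm}
\|D\|=\max_{0\neq h\in B}\,(|D(h)|-|h|).
\end{equation}
The degree function on $B$ determines the one on $\Lambda$, and hence determines the norm.

We shall work in the submodule
\[
E=\{D\in{\cal D}: D(z_1)=\ldots=D(z_k)=0\}=\partial_x\Lambda\oplus\partial_y\Lambda ,
\]
where $\partial_x,\partial_y$ refer to the basis $(x,y,Z)$.

Fix an integer $L\geq 0$, an element $b\in C\setminus F$, and a word $a$ in $Z$ such that
\begin{equation}\label{hyp}
\mbox{every $z_i$ occurs in $a$ at least $\max(2,3L^2)$ times.}
\end{equation}
The polynomial ring $F[s,t]$ acts on $B$ by $s\cdot h=ah$ and $t\cdot h=hb$. This action is always written with a dot. We also identify $F(t)[s]$ with a subring of $\Lambda$ by putting $s=a$ and $t=\gamma(b)$. Then $|R|=|a|\deg_sR$ for $0\neq R\in F(t)[s]$, and
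\[
D(R\cdot h)=R\,D(h),\qquad D\in E,\ R\in F[s,t],\ h\in B.
\]

Call a pair $(P,Q)$ of coprime elements of $F[s,t]$ {\em admissible} if $\deg_sQ\geq1$ and $P,Q$ lie in the ideal $(s,\pi)$ for some irreducible $\pi\in F[t]$. The basic example is $(P,Q)=(t,s)$. Given an admissible pair, choose $U,V\in F(t)[s]$ with
\[
PU-QV=1,\qquad \deg_sU<\deg_sQ,
\]
and put
\[
w=P\cdot x-Q\cdot y,\qquad \Theta=\partial_xQ+\partial_yP,\qquad e=\partial_xU+\partial_yV .
\]
Then $E=e\Lambda\oplus\Theta\Lambda$, $e(w)=1$ and $\Theta(w)=0$.

Let $W$ be the subalgebra of $B$ generated by $Z$ and $w$. For $p\in W$ put
\[
\delta_p=(x+Q\cdot p,\ y+P\cdot p,\ Z).
\]
This endomorphism fixes $W$ pointwise. Hence $\delta_p\delta_q=\delta_{p+q}$, and $\delta_p$ is an automorphism. Write $\delta_p=(f,g,Z)$ and let $\partial_f,\partial_g$ be the Fox derivatives of this basis. Since $\Theta(p)=0$, we have
\begin{equation}\label{same}
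w=P\cdot f-Q\cdot g,\qquad \Theta=\partial_fQ+\partial_gP .
\end{equation}

\begin{theor}\label{t1}
Assume (\ref{hyp}) and let $(P,Q)$ be admissible.
\begin{itemize}
\item[(i)] For every basis $X$ of $B$ and every positive $\omega$ there is a unique $e_X\in E$ such that
\[
e_X(w)=1,\qquad \|e_X\|_{X,\omega}<\|\Theta\|_{X,\omega}.
\]
It does not depend on $\omega$.
\item[(ii)] If $\delta_p=(f,g,Z)$, then $e_X=\partial_fU+\partial_gV$ for every basis $X$ containing $f$. In particular, $e_{id}=e$.
\item[(iii)] If $\varphi\in G_L$, then $e_\varphi=e$.
\end{itemize}
\end{theor}

The rest of this section is devoted to consequences of this theorem.

\begin{co}\label{c1}
Assume (\ref{hyp}), let $(P,Q)$ be admissible, and let $p\in W$. If $p\in C$, then $\delta_p$ is tame. If $p\notin C$, then $x+Q\cdot p$ is not a component of any element of $G_L$.
\end{co}
\Proof
For $p\in C$ the automorphism $\delta_p$ is a product of two elementary ones. Suppose that $f=x+Q\cdot p$ is a component of $\varphi\in G_L$. Theorem \ref{t1} gives $\partial_fU+\partial_gV=e_\varphi=e$. Evaluating at $f$, we get $U=U+Q\,e(p)$, so $e(p)=0$. Since also $\Theta(p)=0$, every element of $E$ vanishes on $p$. Thus $\partial_x(p)=\partial_y(p)=0$, and $p\in C$. $\Box$

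\medskip

\noindent{\bf Proof of Theorems \ref{tA} and \ref{tB}.}
Take $(P,Q)=(t,s)$ and $b=z_1$. Theorem \ref{tA} is the case $L=0$, $p=w$ of Corollary \ref{c1}. For arbitrary $L$, choose $a$ satisfying (\ref{hyp}). Since $w^i-w^j\notin C$ for $i\neq j$, the automorphisms $\delta_{w},\delta_{w^2},\ldots$ lie in distinct cosets of $G_L$. $\Box$

\medskip

For $M\in GL_2(F[s,t])$ let $\varphi_M$ be the automorphism of $B$ which fixes $Z$ and sends the column $(x,y)^T$ to $M\cdot(x,y)^T$. Let $GE_2(F[s,t])$ be the group generated by the elementary and the invertible diagonal matrices. The next statement is an analogue of \cite[Corollary 2.2]{U07} for all ranks and all fields.

\begin{co}\label{c2}
Assume (\ref{hyp}). If $M\in GE_2(F[s,t])$, then $\varphi_M$ is tame. Otherwise $\varphi_M\notin G_L$.
\end{co}
\Proof
We have $\varphi_M\varphi_{M'}=\varphi_{M'M}$. This proves the first claim and shows that $\Gamma=\{M:\varphi_M\in G_L\}$ is a group containing $GE_2=GE_2(F[s,t])$.

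Suppose that $\Gamma\neq GE_2$. An invertible matrix with a zero entry lies in $GE_2$. Choose $M\in\Gamma\setminus GE_2$ whose first column $(\alpha,\beta)^T$ has $\deg_s\alpha+\deg_s\beta$ minimal. We may assume that $\deg_s\alpha\geq\deg_s\beta$. If the degrees were equal, the Euclidean algorithm in $F[t]$, applied to the leading coefficients, would lower one of them. So $\deg_s\alpha>\deg_s\beta$, and we can write
\[
\alpha=q\beta+\rho,\qquad 0\neq q\in sF(t)[s],\qquad \deg_s\rho\leq\deg_s\beta .
\]
By minimality $q\notin F[s,t]$. Write $q=Q/P$ in lowest terms. Then $P\in F[t]\setminus F$ and $s$ divides $Q$, so $(P,Q)$ is admissible. For this pair $e=\partial_xP^{-1}$.

Consider the basis $\varphi_{M^{-1}}=(f,g,Z)\in G_L$ with unit weights. We have
\[
\partial_f=\partial_x\alpha+\partial_y\beta=eP\rho+\Theta P^{-1}\beta .
\]
Here $|P\rho|\leq|P^{-1}\beta|$, and $\|e\|<\|\Theta\|$ by Theorem \ref{t1}. Hence $\|\partial_f\|\geq\|\Theta\|>\|e\|$. But $\|\partial_f\|=-1$, and no nonzero derivation has smaller norm. $\Box$

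\medskip

The wildness of the Anick automorphism was detected in \cite{U07} in a quotient satisfying a polynomial identity. No such quotient detects all wild automorphisms.

\begin{co}\label{c3}
For every nonzero T-ideal $I$ of $B$ there is a wild automorphism of $B$ which induces the identity on $B/I$.
\end{co}
\Proof
Use the data of Theorem \ref{tA}. Take $0\neq h\in I$ and put
\[
p=h(z_1w,z_1^2w,\ldots,z_1^nw)\,w\in I\cap W .
\]
The substitution $y=0$ sends $z_1^iw$ to $z_1^ixz_1$. None of these words is a prefix of another, so they generate a free algebra freely. Hence $p\neq0$. Since $p$ vanishes at $x=y=0$, it does not lie in $C$. Thus $\delta_p$ is wild. $\Box$

\begin{co}\label{c4}
The free alternative algebra of any rank $n\geq 3$ has wild automorphisms. If the characteristic of $F$ is not $2$, the same is true of the free Jordan algebra and the free special Jordan algebra.
\end{co}
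\Proof
Let $A$ be one of these algebras, with free generators $x,y,Z$. It maps naturally to $B$, taken with the Jordan product in the last two cases. This gives a homomorphism $\Aut A\to\Aut B$ which preserves elementary automorphisms. So it suffices to lift one wild automorphism of $B$ to $A$.

Put $a=b=z_1\cdots z_kz_k\cdots z_1$. This word is the image of an element $a'$ of the subalgebra of $A$ generated by $Z$. In the Jordan cases $a'$ is obtained from $z_k^2$ by triple products. In the alternative case let $P',Q'$ be right and left multiplication by $a'$. In the Jordan cases let $P'=2R_{a'}$ and $Q'=2R_{a'}^2-R_{(a')^2}$, where $R_v$ is multiplication by $v$. In each case $P'$ and $Q'$ commute.

Put $w'=P'x-Q'y$. The endomorphisms $(x\pm Q'w',\,y\pm P'w',\,Z)$ fix $w'$ and are inverse to each other. They induce $\delta_{\pm w}$ for the admissible pair $(t,s)$ in the alternative case, and for $(s+t,st)$ in the Jordan cases. Now apply Corollary \ref{c1} with $L=0$. $\Box$

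\medskip

\noindent{\bf Remark.}
Some hypothesis involving all the $z_i$ is necessary. Suppose that $a$, $b$ and $p$ do not involve $z_k$, and let $\sigma$ be the elementary automorphism $z_k\mapsto z_k+p$. Then $\delta_p=\sigma\delta_{z_k}\sigma^{-1}\delta_{z_k}^{-1}$ is tame. This is the argument of Smith \cite{Smith}. It shows that every $\delta_p$ becomes tame in rank $n+1$, so our examples do not decide whether all automorphisms of $B_n$ are stably tame. Note also that (\ref{hyp}) excludes Anick's original word $a=z$.

\section{Degree estimates}

The first lemma is Cohn's weak algorithm for free modules (see \cite[Chapter 2]{Cohn}). We include a proof, since we use real weights and coefficients in $K$. For positive weights there are only finitely many words of weight below any given bound.

\begin{lm}\label{l1}
Let $X$ be a basis, let $\omega$ be positive, and let $m_1,\ldots,m_l$ be real numbers. For $v=(v^1,\ldots,v^l)\in\Lambda^l$ put $N(v)=\max_i(|v^i|-m_i)$. If nonzero vectors $v_1,\ldots,v_r$ are right linearly dependent over $\Lambda$, then there are an index $j$ and elements $q_i\in\Lambda$, $i\neq j$, such that
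\[
N(v_i)+|q_i|\leq N(v_j),\qquad N\Bigl(v_j-\sum_{i\neq j}v_iq_i\Bigr)<N(v_j).
\]
The same holds for left dependence, with the coefficients on the left.
\end{lm}
\Proof
Let a bar denote the highest homogeneous part. The highest part of a nontrivial relation $\sum v_i\lambda_i=0$ is a relation $\sum_{i\in J}\bar v_i\bar\lambda_i=0$, where $\lambda_i\neq0$ and $N(v_i)+|\lambda_i|$ is constant for $i\in J$. Choose $j\in J$ with $|\lambda_j|$ minimal. Let $u$ be a word occurring in $\bar\lambda_j$, with coefficient $\kappa\in K^*$.

Let $\tau:\Lambda\to\Lambda$ be the $K$-linear map which sends each word $u'u$ to $u'$ and all other words to $0$. A word of weight at least $|u|$ is not a proper suffix of $u$. Therefore $\tau(\mu\bar\lambda_i)=\mu\tau(\bar\lambda_i)$ for all $\mu\in\Lambda$ and $i\in J$. We obtain $\sum_{i\in J}\bar v_i\tau(\bar\lambda_i)=0$, and $\tau(\bar\lambda_j)=\kappa$. Take $q_i=-\tau(\bar\lambda_i)\kappa^{-1}$ for $i\in J\setminus\{j\}$, and $q_i=0$ for $i\notin J$. The left version is symmetric. $\Box$

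\begin{lm}\label{l2}
Let $\lambda,\mu\in\Lambda$, $\lambda\neq0$ and $\Lambda\lambda+\Lambda\mu=\Lambda$. Then there is $c\in\Lambda$ such that
\[
|\mu-c\lambda|_{X,\omega}<|\lambda|_{X,\omega}
\]
for all bases $X$ and all positive $\omega$ simultaneously.
\end{lm}
\Proof
The elements $\lambda,\mu$ are left linearly dependent. This is clear if $\lambda$ is a unit. Otherwise write $\rho\lambda+\sigma\mu=1$. Then $(\lambda\rho-1)\lambda+\lambda\sigma\mu=0$ is a nontrivial relation.

Fix one basis with positive weights. If $|\mu|\geq|\lambda|$, then by Lemma \ref{l1} we can lower $|\mu|$ by subtracting a left multiple of $\lambda$. Indeed, if the lemma lowers $|\lambda|$ instead, then the degrees are equal and the multiplier lies in $K^*$, so it can be inverted. Such subtractions preserve left dependence. Thus the Euclidean algorithm applies and terminates. With $r_{-1}=\mu$ and $r_0=\lambda$ it gives
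\[
r_{i-1}=q_ir_i+r_{i+1}\quad(0\leq i\leq l),\qquad |r_0|>\ldots>|r_l|\geq0,\qquad r_{l+1}=0 .
\]
For $i\geq1$ we have $|q_i|>0$, that is, $q_i\notin K$.

Let $|\cdot|'$ be given by any other basis and positive weights. Then $|q_i|'>0$ for $i\geq1$. So $|r_i|'>|r_{i+1}|'$ implies $|r_{i-1}|'>|r_i|'$ for these $i$. Descending induction gives $|r_0|'>|r_1|'$, and we take $c=q_0$. $\Box$

\medskip

Call $D\in E$ {\em unimodular} if some $\Lambda$-linear map $E\to\Lambda$ sends $D$ to $1$. For a basis $X$ with weights $\omega$ put
\[
S=|z_1|+\ldots+|z_k|,\qquad m=\max_i|z_i|,\qquad \omega_{\max}=\max_j\omega_j .
\]
The essential feature of the next bound is that it does not involve $|x|$ or $|y|$.

\begin{lm}\label{l3}
Let $X$ be a basis and let $\omega$ be positive, with $\omega_{\max}\leq m$. Then there is a unimodular $D\in E$ with
\[
\|D\|\leq 2S-(\omega_1+\ldots+\omega_n).
\]
\end{lm}
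\Proof
Put $\Omega=\sum_j\omega_j$. The map
\[
{\cal D}\longrightarrow\Lambda^k,\qquad D\longmapsto (D(z_1),\ldots,D(z_k)),
\]
is surjective with kernel $E\neq0$. Put $N(D)=\max_i(|D(z_i)|-|z_i|)$. Then $N(D)\leq\|D\|$ by (\ref{norm}), and $N(D)\geq-m$ for $D\notin E$.

We consider $\Lambda$-bases $D_1,\ldots,D_n$ of ${\cal D}$ together with numbers $h_1,\ldots,h_n\in[-m,0]$ such that
\begin{equation}\label{inv}
N(D_j)\leq h_j,\qquad \|D_j\|\leq-\Omega-\sum_{i\neq j}h_i\qquad(1\leq j\leq n).
\end{equation}
We start from $D_j=\partial_j$ and $h_j=-\omega_j$.

Suppose that no $D_j$ lies in $E$. First replace each $h_j$ by $N(D_j)$. No $h_j$ increases, so (\ref{inv}) is preserved. The images of $D_1,\ldots,D_n$ in $\Lambda^k$ are nonzero and right dependent. Lemma \ref{l1} gives an index $j$ and a derivation
\[
D_j'=D_j-\sum_{i\neq j}D_iq_i,\qquad h_i+|q_i|\leq h_j,\qquad N(D_j')<N(D_j).
\]
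For $i\neq j$ we have
\[
\|D_iq_i\|\leq-\Omega-\sum_{l=1}^nh_l+h_i+|q_i|\leq-\Omega-\sum_{l\neq j}h_l .
\]
So (\ref{inv}) remains true when $D_j$ is replaced by $D_j'$. The function $N$ takes only finitely many values in $[-m,0]$. Hence after finitely many steps some $D_j$ lies in $E$. It is unimodular, being a member of a $\Lambda$-basis of ${\cal D}$.

It remains to estimate the $k+1$ numbers $h_i$, $i\neq j$. Number $Z$ so that $|z_1|\leq\ldots\leq|z_k|$, and let $1\leq l\leq k$. The vectors $(D_i(z_1),\ldots,D_i(z_l))$, $i\neq j$, generate $\Lambda^l$. Since $\Lambda$ has a homomorphism onto $K$, at least $l$ of them are nonzero. For each of these, $h_i\geq N(D_i)\geq-|z_l|$. Thus the $l$th largest of our numbers is at least $-|z_l|$, and the smallest is at least $-m$. Their sum is at least $-S-m\geq-2S$, and (\ref{inv}) gives $\|D_j\|\leq2S-\Omega$. $\Box$

\begin{lm}\label{l4}
Let $(P,Q)$ be admissible. For every basis $X$ and all weights $\omega_j\geq0$,
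\[
\|\Theta\|\geq|a|-\omega_{\max}.
\]
\end{lm}
\Proof
Put $O=\gamma(B)$ and $\Lambda_0=O\otimes B$. By (\ref{fox}), the Fox derivatives of any basis take values in $\Lambda_0$. Let $\pi$ be as in the definition of an admissible pair, and consider the left ideal $I=O\pi\otimes B$ of $\Lambda_0$.

The ideal $O\pi\cap F[t]$ of $F[t]$ contains $\pi$. It does not contain $1$, because $\pi(b)$ is a nonconstant element of $B$. Hence it equals $\pi F[t]$. As the powers of $a$ are linearly independent, we get $I\cap F[s,t]=\pi F[s,t]$.

Write $P=P_1s+P_2\pi$ and $Q=Q_1s+Q_2\pi$ in $F[s,t]$. Then
\[
\Theta=D_1a+D_2\pi,\qquad D_i=\partial_xQ_i+\partial_yP_i ,
\]
and $D_1,D_2$ take values in $\Lambda_0$. Suppose that $D_1(X_j)\in I$ for all $j$. By (\ref{fox}) all values of $D_1$ lie in $I$, including $D_1(x)=Q_1$ and $D_1(y)=P_1$. Then $\pi$ divides both $P$ and $Q$, which is impossible.

So $D_1(X_j)\notin I$ for some $j$. Choose an $F$-linear map $\ell:K\to F$ which vanishes on $O\pi$ and for which $v=(\ell\otimes id)(D_1(X_j))\in B$ is nonzero. The map $\ell\otimes id$ does not raise degrees, and it sends $\Theta(X_j)$ to $va$. Hence $|\Theta(X_j)|\geq|a|$. $\Box$

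\section{The invariant of a basis}

In this section we assume (\ref{hyp}) and fix an admissible pair. Call $D\in E$ {\em short} for $(X,\omega)$ if $D$ is unimodular and $\|D\|_{X,\omega}<\|\Theta\|_{X,\omega}$. A short derivation does not lie in $\Theta\Lambda$.

\begin{lm}\label{l5}
For every basis $X$ and every positive $\omega$ there is a short derivation. If $\omega_{\max}\leq m$, the derivation of Lemma \ref{l3} is short.
\end{lm}
\Proof
By (\ref{hyp}) we have $|a|\geq2S$. If $\omega_{\max}\leq m$, then Lemmas \ref{l3} and \ref{l4} give
\[
\|D\|\leq2S-\sum_j\omega_j<|a|-\omega_{\max}\leq\|\Theta\| .
\]
If $\omega_j=\omega_{\max}>m$, then no $z_i$ involves $X_j$. So $\partial_j$ is a unimodular element of $E$, and $\|\partial_j\|=-\omega_{\max}<\|\Theta\|$ by Lemma \ref{l4}. $\Box$

\begin{lm}\label{l6}
Statement (i) of Theorem \ref{t1} holds. If one derivation is short for both $(X,\omega)$ and $(X',\omega')$, where $\omega$ and $\omega'$ are positive, then $e_X=e_{X'}$.
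\end{lm}
\Proof
The elements of $E$ with value $1$ at $w$ form the coset $e+\Theta\Lambda$. Two distinct elements of this coset differ by a derivation of norm at least $\|\Theta\|$. So at most one of them has norm less than $\|\Theta\|$.

Let $D=e\lambda+\Theta\mu$ be short for $(X,\omega)$. Then $\lambda\neq0$, and $\Lambda\lambda+\Lambda\mu=\Lambda$ since $D$ is unimodular. Take $c$ as in Lemma \ref{l2}. From
\[
(e+\Theta c)\lambda=D-\Theta(\mu-c\lambda)
\]
we obtain
\[
\|e+\Theta c\|+|\lambda|\leq\max(\|D\|,\ \|\Theta\|+|\mu-c\lambda|)<\|\Theta\|+|\lambda| .
\]
Thus $e+\Theta c$ is the required element for $(X,\omega)$.

The strict inequality $\|e+\Theta c\|<\|\Theta\|$ persists under small changes of $\omega$. By uniqueness, the required element is a locally constant function of $\omega$. The set of positive weights is connected, so this function is constant. The last assertion holds because $c$ depends only on $D$. $\Box$

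\begin{lm}\label{l7}
Let $X$ and $X'$ be bases of $B$. Then $e_X=e_{X'}$ in each of the following cases:
\begin{itemize}
\item[(a)] $X'$ is obtained from $X$ by an elementary transformation;
\item[(b)] $L\geq1$, and the elements of each basis have degree at most $L$ in the other;
\item[(c)] $L\geq1$, $X_n=X_n'$, and $X_1,\ldots,X_{n-1}$ generate the same subalgebra $B'$ as $X_1',\ldots,X_{n-1}'$.
\end{itemize}
\end{lm}
\Proof
(a) Let $X_i'=\alpha X_i+f$. Since $f$ does not involve $X_i$, there is a positive $\omega$ with $\omega_i\geq|f|$. Then $|X_j'|_{X,\omega}\leq\omega_j$ and $|X_j|_{X',\omega}\leq\omega_j$ for all $j$. So the two degree functions coincide. By (\ref{norm}) the two norms coincide, and $e_X=e_{X'}$.

(b) Use unit weights, and mark by a prime everything that refers to $X'$. We have $|\lambda|'\leq L|\lambda|$, $S\leq LS'$ and $S'\geq1$. Lemmas \ref{l3} and \ref{l5} give a derivation $D$ which is short for $X$ and has $\|D\|\leq2S-n<2S$. By (\ref{norm}), $|D(X_j')|<2S+L$ for all $j$. Using (\ref{hyp}) and Lemma \ref{l4}, we get
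\[
\|D\|'+1<L(2S+L)\leq3L^2S'\leq|a|'\leq\|\Theta\|'+1 .
\]
So $D$ is also short for $X'$, and Lemma \ref{l6} applies.

(c) The derivative $\partial_n$ is the same for both bases. If all $z_i$ lie in $B'$, then $\partial_n\in E$. By Lemma \ref{l4} it is short for both bases with unit weights, and we are done.

Otherwise consider the weights $(\varepsilon,\ldots,\varepsilon,1)$, $0\leq\varepsilon\leq1$. We use the subscript $\varepsilon$ for quantities that refer to $X$ with these weights. For $\varepsilon=0$ the two bases define the same degree function, namely the degree in $X_n$, and hence the same norm. Some $z_i$ involves $X_n$, so $S_0\geq1$ and $m_\varepsilon\geq1=\omega_{\max}$. Choose $\varepsilon>0$ with $2S_\varepsilon<3S_0$, and take $D$ from Lemma \ref{l3} for this $\varepsilon$. Then
\[
\|D\|_0\leq\|D\|_\varepsilon+\varepsilon\leq2S_\varepsilon-1<3S_0-1\leq|a|_0-1\leq\|\Theta\|_0 .
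\]
Now keep $D$ fixed. By continuity it is short for both bases with weights $(\eta,\ldots,\eta,1)$, when $\eta>0$ is small. Again Lemma \ref{l6} applies. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{t1}.}
Statement (i) was proved in Lemma \ref{l6}.

(ii) Put $e'=\partial_fU+\partial_gV$. By (\ref{same}), $e'(w)=1$ and $E=e'\Lambda\oplus\Theta\Lambda$. Let $X$ be a basis containing $f$, with unit weights. Lemmas \ref{l3} and \ref{l5} give a short derivation $D=e'\lambda+\Theta\mu$ with $\|D\|\leq2S-n$. Here $\lambda\neq0$, and
\[
|U\lambda+Q\mu|=|D(f)|\leq2S-n+1<|a| .
\]
We have $|U|<|Q|$ and $|Q|\geq|a|$. If $|\mu|\geq|\lambda|$, the left side would equal $|Q|+|\mu|\geq|a|$. Therefore $|\mu|<|\lambda|$. The equality $e'\lambda=D-\Theta\mu$ now gives $\|e'\|<\|\Theta\|$, and so $e_X=e'$.

(iii) The automorphisms $\psi$ such that $e_{\theta\psi}=e_\theta$ for all $\theta\in\Aut B$ form a group. The components of $\theta\psi$ are obtained by substituting the components of $\theta$ into those of $\psi$. Hence, by Lemma \ref{l7}, this group contains all the generators of $G_L$. For $\varphi\in G_L$ we conclude that $e_\varphi=e_{id}=e$. $\Box$

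\begin{thebibliography}{99}

\bibitem{Cohn64} P.\,M.\,Cohn, Subalgebras of free associative algebras, Proc. London Math. Soc. (3) 14 (1964), 618--632.

\bibitem{Cohn66} P.\,M.\,Cohn, On the structure of the $GL_2$ of a ring, Publ. Math. IH\'ES 30 (1966), 5--53.

\bibitem{Cohn} P.\,M.\,Cohn, Free rings and their relations, 2nd ed., Academic Press, London, 1985.

\bibitem{Czer} A.\,J.\,Czerniakiewicz, Automorphisms of a free associative algebra of rank 2, I, II, Trans. Amer. Math. Soc. 160 (1971), 393--401; 171 (1972), 309--315.

\bibitem{DL} W.\,Dicks, J.\,Lewin, A Jacobian conjecture for free associative algebras, Comm. Algebra 10 (1982), 1285--1306.

\bibitem{Dnestr} Dniester Notebook: Unsolved problems in the theory of rings and modules, 4th ed., Novosibirsk, 1993.

\bibitem{DY} V.\,Drensky, J.-T.\,Yu, The strong Anick conjecture is true, J. Eur. Math. Soc. 9 (2007), 659--679.

\bibitem{KM} S.\,Krsti\'c, J.\,McCool, Free quotients of $SL_2(R[x])$, Proc. Amer. Math. Soc. 125 (1997), 1585--1588.

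\bibitem{Kuroda} S.\,Kuroda, Nagata's conjecture on a polynomial automorphism in positive characteristic, arXiv:2609.14611.

\bibitem{LP} S.\,Lamy, P.\,Przytycki, Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es, Ann. H. Lebesgue 4 (2021), 605--651.

\bibitem{Makar} L.\,Makar-Limanov, The automorphisms of the free algebra with two generators, Funktsional. Anal. i Prilozhen. 4 (1970), no.~3, 107--108.

\bibitem{Nagao} H.\,Nagao, On $GL(2,K[x])$, J. Inst. Polytech. Osaka City Univ. Ser. A 10 (1959), 117--121.

\bibitem{Neumann} B.\,H.\,Neumann, On ordered division rings, Trans. Amer. Math. Soc. 66 (1949), 202--252.

\bibitem{SU} I.\,P.\,Shestakov, U.\,U.\,Umirbaev, The tame and the wild automorphisms of polynomial rings in three variables, J. Amer. Math. Soc. 17 (2004), 197--227.

\bibitem{Smith} M.\,K.\,Smith, Stably tame automorphisms, J. Pure Appl. Algebra 58 (1989), 209--212.

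\bibitem{U07} U.\,U.\,Umirbaev, The Anick automorphism of free associative algebras, J. Reine Angew. Math. 605 (2007), 165--178; arXiv:math/0607029.

\bibitem{U24} U.\,Umirbaev, Automorphisms of free metabelian Lie algebras, I, arXiv:2406.12884.

\bibitem{U26} U.\,Umirbaev, Wild automorphisms of free metabelian Lie and associative algebras, arXiv:2611.38290.

\end{thebibliography}

\end{document}
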